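\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Global existence of small solutions of compressible elastodynamics without the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For isotropic hyperelastic materials in $\R^3$, we find a sign condition under which a small perturbation of the rest state stays smooth for all $t\in\R$. We assume neither a null condition nor any symmetry of the solution. The condition holds on an open set of data with an $|x|^{-1}$ tail, and up to a quadratic error it is necessary for decay at the linear rate. For genuinely nonlinear materials, the density gradient decays like $(t\log t)^{-1}$, with a constant that depends only on the material. The same results h-old for irrotational gas flow.
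\end{abstract}

\noindent\textbf{Keywords:} Nonlinear elastic waves; genuine nonlinearity; rarefaction; global existence and stability.

\tableofcontents

\section{Introduction}

A compressible elastic medium filling $\R^3$ is described in Eulerian coordinates by
\begin{equation}\label{E}
\begin{cases}
\pa_t\rho+\dv(\rho u)=0,\\
\pa_t(\rho u)+\dv(\rho u\otimes u)=\dv\big(\rho\,DW(F)F^\top\big),\\
\pa_tF+u\cdot\nabla F=\nabla u\,F,\\
(\rho,u,F)|_{t=0}=(\rho_0,u_0,F_0).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity and $F$ the deformation gradient. The stored energy $W$ is smooth near the identity $I$, objective and isotropic. Put
\[
c_1^2=D^2W(I)[e_1\otimes e_1]^2,\qquad c_2^2=D^2W(I)[e_2\otimes e_1]^2,\qquad \kappa=D^3W(I)[e_1\otimes e_1]^3 .
\]
Our only further assumption is that the speeds of pressure and shear waves satisfy $c_1>c_2>0$. The pressure wave is genuinely nonlinear when $\kappa\ne0$. The model of Hu, Tu, Wang and Wen \cite{HTWW}, whose stress is $\rho FF^\top-\rho^\gamma I$ with $\gamma>1$, is the case
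\begin{equation}\label{Hooke}
W=\frac{|F|^2}2+\frac{(\det F)^{1-\gamma}}{\gamma-1},\qquad c_1^2=1+\gamma,\quad c_2=1,\quad \kappa=-\gamma(\gamma+1).
\end{equation}

Let us first recall what is known near the rest state $(1,0,I)$. Small localized data give almost global solutions, by John \cite{John88} and Klainerman and Sideris \cite{KS}. Under the null condition $\kappa=0$ they are global, by Sideris \cite{Sideris00} and Agemi \cite{Agemi}. When $\kappa\neq0$, John \cite{John84} showed that small radial disturbances with compact support break down. For an irrotational gas, Klainerman, Wang, Yang and Yu \cite{KWYY} recently proved shock formation for small compactly supported data without symmetry. Incompressible materials carry no pressure wave, and their small solutions are global \cite{ST,Lei}. All these global results depend on the absence of a genuinely nonlinear wave, and so they exclude laws such as \eqref{Hooke}.

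Expansion is a second way to avoid singularities. For gases this was shown by Serre \cite{Serre} and Grassin \cite{Grassin}, and near the affine motions of Sideris \cite{Sideris17} in \cite{HJ,SS}. For the law \eqref{Hooke}, it is proved in \cite{HTWW} that the affine solution
\[
\rho=(1+t)^{-3},\qquad u=\frac{x}{1+t},\qquad F=(1+t)I
\]
is stable under small $H^3$ perturbations. This background is far from rest, since its velocity is unbounded and its density tends to zero. One would like to know how much expansion is really needed, and whether a genuinely nonlinear material has stable global motions close to rest. We show that an arbitrarily weak expansion, vanishing at infinity, is enough for every material. We also identify the data that produce it, up to a quadratic error.

Fix $1<\mu<3/2$, and write $\jb y=(1+|y|^2)^{1/2}$ and
\[
\|f\|_{(\nu)}=\sum_{k\le30}\sup_y\,\jb y^{\nu+k}|\nabla^k f(y)| .
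\]
Let $\cX$ be the space of smooth pairs $(w_0,w_1)$ of vector fields such that, for some $m\in\R$,
\[
w_0=m\frac{y}{\jb y}+f,\qquad \|(w_0,w_1)\|_{\cX}:=|m|+\|f\|_{(\mu-1)}+\|w_1\|_{(\mu)}<\infty .
\]
A small element of $\cX$ generates data for \eqref{E} through the diffeomorphism $\xi_0=y+w_0$:
\begin{equation}\label{data}
F_0\circ\xi_0=\nabla\xi_0,\qquad u_0\circ\xi_0=w_1,\qquad \rho_0\det F_0=1 .
\end{equation}
The decisive quantity is the plane integral
\[
\cR(q,\omega)=\frac1{4\pi}\int_{x\cdot\omega=q}\Big(\Delta\rho_0+\frac1{c_1}\,\omega\cdot\nabla\dv u_0\Big)\,dA,\qquad (q,\omega)\in\R\times\mathbb S^2 .
\]
For data of size $\ep$ it is $O(\ep\jb q^{-\mu})$.

\begin{theorem}\label{main}
There are positive constants $\ep_0,C_0,C$, depending only on $W$ and $\mu$, such that the following holds for the data \eqref{data} when $0<\ep\le\ep_0$ and $\|(w_0,w_1)\|_\cX\le\ep$.
\begin{enumerate}
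\item[(i)] Suppose that
\begin{equation}\label{sign}
\kappa\,\cR(q,\omega)\ge C_0|\kappa|\,\ep^2\jb q^{-\mu}\qquad\text{for all }(q,\omega).
\end{equation}
Then \eqref{E} has a unique smooth solution for all $t\in\R$, and
\begin{equation}\label{decay}
\|(\rho-1,u,F-I)(t)\|_{W^{1,\infty}}\le\frac{C\ep}{1+|t|}.
\end{equation}
\item[(ii)] If \eqref{sign} holds and $\kappa\ne0$, then
\begin{equation}\label{law}
\lim_{t\to\pm\infty}|t|\log|t|\;\|\nabla\rho(t)\|_{L^\infty}=\frac{2c_1}{|\kappa|}.
\end{equation}
\item[(iii)] Conversely, for each $K$ there are $\ep_K,C_K>0$ with the following property. If $\ep\le\ep_K$, and the solution exists for all $t\ge0$ and satisfies \eqref{decay} there with $K$ in place of $C$, then
\[
\kappa\,\cR(q,\omega)\ge -C_K|\kappa|\,\ep^2\jb q^{-\mu}\qquad\text{for all }(q,\omega).
\]
\end{enumerate}
\end{theorem}

For $\kappa=0$ condition \eqref{sign} is void, in agreement with \cite{Sideris00,Agemi}. For $\kappa\neq0$ there are two simple ways to meet it.

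\begin{corollary}\label{cor}
Let $\kappa\ne0$. There are $C_1,\ep_1>0$ and a radial field $w_*$, with $(w_*,0)\in\cX$, such that for $0<\ep\le\ep_1$ and $\|(w_0,w_1)\|_\cX\le\ep$ the conclusions of (i) and (ii) hold in each of the following cases.
\begin{enumerate}
\item[(a)] The data satisfy $\sgn(\kappa)\Delta\rho_0\ge c_1^{-1}|\nabla\dv u_0|+C_1\ep^2\jb x^{-2-\mu}$.
\item[(b)] The pair $(w_0,w_1)$ is arbitrary, and the data are generated by $(w_0+\ep w_*,w_1)$.
\end{enumerate}
\end{corollary}

For the law \eqref{Hooke}, case (a) asks for a superharmonic initial density. Case (b) gives a whole ball of global data in $\cX$, whose radius is comparable to its distance from the rest state. In particular, each of John's small singular data gives a global solution after a correction of the same order.

\begin{theorem}\label{euler}
Theorem \ref{main} also holds for the isentropic Euler equations with pressure $\rho^\gamma$, $\gamma>1$, and data
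\[
\rho_0=1+\frac m{\jb x}+f,\qquad \curl u_0=0,\qquad |m|+\|f\|_{(\mu)}+\|u_0\|_{(\mu)}\le\ep .
\]
Here $F$ is omitted, $c_1=\sqrt\gamma$ and $\kappa=-\gamma(\gamma+1)$.
\end{theorem}

For the data \eqref{data}, the divergence theorem gives $\int\cR\,dq=2m$. So when $\kappa\ne0$, condition \eqref{sign} forces $\kappa m>0$. The density then has a tail $-2m/|x|$ and the energy is infinite, which is why there is no conflict with \cite{John84,KWYY}. Part (iii) concerns the decay \eqref{decay} and does not assert that a singularity forms. We do not treat two space dimensions.

The closest earlier work is that of Abbrescia, Speck and Yu \cite{ASY}, who obtain small spherically symmetric Euler flows that are smooth in the entire spacetime. The idea that a slowly decaying tail of the right sign prevents shocks is theirs. Without symmetry, Yu \cite{Yu} constructed future-global irrotational flows from asymptotic data, and Wang \cite{Wang} proved global existence in an exterior region under an expansion condition. To our knowledge, Theorems \ref{main} and \ref{euler} give the first open sets of small nonsymmetric Cauchy data with global smooth solutions for these genuinely nonlinear systems. Theorem \ref{main} also allows shear waves, which have no counterpart in irrotational flow. The logarithm in \eqref{law} goes back to Landau \cite{Landau}, and the inequality in (a) resembles the positivity criterion of Beceanu and Soffer \cite{BS} for free waves.

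We now describe the proof. Let $w$ be the displacement and $r=|y|$, and normalize $c_1=1$. Along an outgoing pressure characteristic with $r-t\approx q$, the quantity $z\approx r\pa_r\dv w$ starts near $\cR(q,\omega)$ and nearly solves $z'=-\kappa z^2/(2t)$. Any negative value of $\kappa z$ makes this equation blow up. The sign must therefore be kept on every characteristic, although $\cR\to0$ as $|q|\to\infty$ and the characteristics with $q\ll0$ have crossed the shear waves.

What makes this possible is a gap in decay. The free wave has infinite energy, and $\cR$ can be as large as $\ep\jb q^{-\mu}$. The nonlinear correction has finite energy, and so contributes only $\ep^2\jb q^{-3/2}$, up to a small loss. We combine slowly growing energies with sharp decay along characteristics, following John \cite{John88}, H\"ormander \cite{Hormander} and Lindblad \cite{Lindblad}. The weighted estimates and the cancellation for shear waves come from \cite{KS,Sideris00}. The tail is split off as the mass term is in \cite{LR}.

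Section \ref{sec2} proves the Lagrangian form of Theorem \ref{main}. Section \ref{sec3} returns to Eulerian coordinates and proves the results stated above.

\section{Global well-posedness in Lagrangian coordinates}\label{sec2}

\subsection{Reformulation in Lagrangian coordinates}

Let $\xi=y+w(y,t)$ be the flow map starting from $\xi_0$. Then
\begin{equation}\label{change}
u\circ\xi=\pa_tw,\qquad F\circ\xi=I+\nabla w,\qquad \rho\circ\xi=1/\det(I+\nabla w).
\end{equation}
By the Piola identity, \eqref{E} is equivalent to $\pa_t^2w=\dv DW(I+\nabla w)$ while $\nabla w$ is small. Passing to the time variable $c_1t$ replaces $u,W,\kappa$ by $u/c_1,W/c_1^2,\kappa/c_1^2$ and leaves $\cR$ unchanged. So we assume $c_1=1$ and $c_2=c\in(0,1)$.

Write $\pa=(\pa_t,\nabla)$, and sum Greek indices from $0$ to $3$. The problem becomes
\begin{equation}\label{L}
Lw=h^{\alpha\beta}(\pa w)\pa_\alpha\pa_\beta w,\qquad (w,\pa_tw)|_{t=0}=(w_0,w_1),
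\end{equation}
where
\[
L=\pa_t^2-\cA,\qquad \cA=c^2\Delta+(1-c^2)\nabla\dv=\Delta+(1-c^2)\curl\curl .
\]
The $h^{\alpha\beta}=h^{\beta\alpha}$ are smooth symmetric matrices with $h^{\alpha\beta}(0)=0$ and $h^{00}=0$. In elasticity $h^{0j}=0$ as well, but we keep these terms for Section \ref{sec32}.

Let $\omega=y/r$, $\Pi_1=\omega\otimes\omega$ and $\Pi_2=I-\Pi_1$. When $i\in\{1,2\}$ is fixed, put
\[
X=(-c_i,\omega),\qquad B_i(\zeta)=X_\alpha X_\beta\,Dh^{\alpha\beta}(0)[\zeta\otimes X]\quad(\zeta\in\R^3).
\]
Thus $\zeta''\cdot B_i(\zeta)\zeta'=D^3W(I)[\zeta\otimes\omega,\zeta'\otimes\omega,\zeta''\otimes\omega]$. The energy $W$ is invariant under conjugation by rotations. The rotation through $\pi$ about $\omega$ changes the sign of $\zeta\otimes\omega$ when $\zeta\perp\omega$. Hence
\begin{equation}\label{structure}
\Pi_1B_1(\omega)\omega=\kappa\omega,\qquad \Pi_2B_2(\zeta)\zeta'=0\quad\text{for }\zeta,\zeta'\perp\omega .
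\end{equation}
The linear part of $\cR$ is
\[
\cR_0(q,\omega)=\frac1{4\pi}\int_{y\cdot\omega=q}\big(\omega\cdot\nabla\dv w_1-\Delta\dv w_0\big)\,dA .
\]

\begin{theorem}\label{lag}
There are $\ep_0,C_0,C>0$ such that the following holds for $0<\ep\le\ep_0$ and $\|(w_0,w_1)\|_\cX\le\ep$.
\begin{enumerate}
\item[(i)] If
\begin{equation}\label{sign0}
\kappa\cR_0\ge C_0|\kappa|\ep^2\jb q^{-\mu},
\end{equation}
then \eqref{L} has a unique smooth solution for $t\ge0$, and
\begin{equation}\label{decay0}
|\pa w|+|\pa^2w|\le C\ep(1+t)^{-1}.
\end{equation}
\item[(ii)] If also $\kappa\ne0$, then $t\log t\,\|\nabla\dv w(t)\|_{L^\infty}\to2/|\kappa|$.
\item[(iii)] If a solution on $t\geq0$ satisfies \eqref{decay0} with a constant $K$, and $\ep\le\ep_K$, then $\kappa\cR_0\ge-C_K|\kappa|\ep^2\jb q^{-\mu}$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Perturbations of free waves}

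We use the translations $\pa_\alpha$ and the fields
\[
S=t\pa_t+r\pa_r,\qquad \Omega_j\phi=\Omega_j^0\phi-e_j\times\phi,\qquad\text{where }\Omega^0=y\times\nabla .
\]
They satisfy $L\Omega_j=\Omega_jL$ and $LS=(S+2)L$. Their commutators with $\pa$ are combinations of the $\pa_\alpha$.

We give each $\pa_\alpha$ \emph{weight one}, and $S$ and $\Omega_j$ \emph{weight two}. A product of these fields is denoted by $\Gamma^a$, and its total weight by $|a|$. Set
\[
|\pa^j\phi|_k=\sum_{|a|\le k}|\pa^j\Gamma^a\phi|,\qquad s=1+t+r,\qquad d=1+\min_{i=1,2}|r-c_it| .
\]
Then $|\pa\phi|_1$ is comparable to $|\pa\phi|+|\pa^2\phi|$, and $|\pa^2\phi|_k\le C|\pa\phi|_{k+1}$.

Let $w^0$ solve $Lw^0=0$ with data $(w_0,w_1)$. We write
\[
w=w^0+v .
\]

\begin{lemma}\label{free}
For $t\ge0$ and $j=0,1,2$,
\begin{equation}\label{free1}
|\pa^{1+j}w^0|_{20}\le C\ep s^{-1}d^{-j},\qquad\text{and}\qquad |\pa w^0|_{20}\le C\ep s^{-1}d^{1-\mu}\quad\text{if }r\le t-1 .
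\end{equation}
Moreover $|\cR_0|\le C\ep\jb q^{-\mu}$, and along the ray $y=(t+q)\omega$,
\begin{equation}\label{free2}
\lim_{t\to\infty}\big(-r\,\pa_t\dv w^0\big)=\cR_0(q,\omega).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi$ be a smooth even function with $\Psi(q)=|q|$ for $|q|\ge1$. We can write $w_0=m\nabla[\Psi(r)]+\tilde f$ with $\|\tilde f\|_{(\mu-1)}\le C\ep$. The free wave with data $(\nabla[\Psi(r)],0)$ is $\nabla\Phi$, where
\begin{equation}\label{Phi}
\Phi=\frac{H(r+t)+H(r-t)}{2r},\qquad H(q)=q\Psi(q).
\end{equation}
For $r\le t-1$ we have $\Phi=2t$, so all second derivatives of $\Phi$ vanish. For $r\ge t-1$ and $s\ge10$ we have $r\simeq s$, and differentiation gives $|\pa^{2+j}\Phi|\le C_js^{-1}\jb{r-t}^{-j}$ for all $j\geq0$. The function $S\Phi$ has the form \eqref{Phi} with $qH'-H$ in place of $H$, and this again equals $q|q|$ for $|q|\ge1$. Also $\Omega_j^0\Phi=0$. Hence $m\nabla\Phi$ satisfies \eqref{free1}.

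Next apply the Helmholtz projections to $(\tilde f,w_1)$. They preserve bounds of the form $|\nabla^kg|\le C\ep\jb y^{-\nu-k}$, $0<\nu<3$, with the loss of one derivative. To see this, split the singular integral smoothly at distance $\jb y/2$ from $y$. Put the derivatives on $g$ in the near part and on the kernel in the far part.

So $w^0-m\nabla\Phi=w^{(1)}+w^{(2)}$ with $(\pa_t^2-c_i^2\Delta)w^{(i)}=0$. For $|a|\le20$, the function $\phi=\pa^{1+j}\Gamma^aw^{(i)}$ solves the same wave equation. At $t=0$ it satisfies $|\phi|+\jb y|\pa\phi|\le C\ep\jb y^{-\nu}$ with $\nu=\mu+j>1$. Kirchhoff's formula gives
\[
|\phi|\le\frac{C\ep s}{rt}\int_{|r-c_it|}^{r+c_it}\lambda\jb\lambda^{-\nu-1}\,d\lambda\le C\ep s^{-1}\jb{r-c_it}^{1-\nu}.
\]
This proves \eqref{free1}.

Finally, $g=\pa_t\dv w^0$ solves the wave equation with speed one and data $g_0=\dv w_1$, $g_1=\Delta\dv w_0$. Since $\Delta^2r=0$ for $r>0$, we have $|g_1|+|\nabla g_0|\le C\ep\jb y^{-2-\mu}$. This gives the bound for $\cR_0$. With $n$ the outer normal,
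\[
g(y,t)=\frac1{4\pi t}\int_{|y'-y|=t}\big(g_1+n\cdot\nabla g_0+t^{-1}g_0\big)\,dA .
\]
For $y=(t+q)\omega$ the spheres converge locally to the plane $y'\cdot\omega=q$, and $n\to-\omega$. Their area inside $\{|y'|\le\lambda\}$ is at most $C\lambda^2$, so the tails of the integrals are uniformly small. This gives \eqref{free2}.
\end{proof}

We fix the parameters
\[
\sigma=\frac{\mu-1}3,\qquad \eta=\sigma\Big(\frac32-\mu\Big),\qquad \delta=\frac\eta{50},\qquad \theta=\frac14\min\{c,1-c\}.
\]
Thus $\sigma<1/6$, $\eta<\sigma/2$ and $\eta<3/2-\mu$. Choose $t_0\ge1$ so that $2\le t^\sigma\le\theta t$ for $t\ge t_0$. The pressure zone and the shear zone are the disjoint sets
\[
\cZ_i=\{t\ge t_0,\ |r-c_it|\le t^\sigma\},\qquad i=1,2 .
\]

\subsection{Local existence and uniqueness}

We use the classical local theory for symmetric systems of the form \eqref{L}; see \cite{HKM,John88} and \cite[Chapter 6]{Hormander}. There is $\ep_*>0$ such that, while $|\pa w|\le\ep_*$, smooth solutions exist locally, are unique, and propagate with speed at most $2$. They can be continued as long as $|\pa w|\le\ep_*/2$ and $\pa^2w$ is bounded. Because the speed is finite, only uniformly local Sobolev norms of the data are needed. Let $T^*$ be the maximal time of existence.

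\begin{pro}\label{local}
For small $\ep$ we have $T^*>t_0$. If $t<T^*$, and either $t\le t_0$ or $r\ge8t$, then
\begin{equation}\label{far}
|\pa^{1+k}v|\le C\ep^2s^{-2-k},\qquad 0\le k\le22 .
\end{equation}
\end{pro}

\begin{proof}
Let $R=|y_0|\ge1$. The function $w_R(y,t)=R^{-1}w(y_0+Ry,Rt)$ solves the same equation as $w$. On the ball $|y|\le1/2$, the initial value of $\pa w_R$ is $O(\ep/R)$ in $H^{29}$. By the energy estimate, this bound persists on the sections of the cone $|y|\le\frac12-2t$, $t\le\frac18$.

The rescaled function $v_R$ has zero data, and $Lv_R=O(\ep^2/R^2)$ in $H^{28}$. Hence $\pa v_R=O(\ep^2/R^2)$ in $H^{28}$ on the same sections. Sobolev's inequality, with the equation for time derivatives, gives \eqref{far} for $r\ge\max\{1,8t\}$. The bounded region $t\le t_0$, $r\le8t_0$ is treated in the same way without rescaling.
\end{proof}

It follows that the quantities
\[
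E_k(t)=\big\||\pa v(t)|_k\big\|_{L^2},\qquad M_k(t)=(1+t)\big\||\pa w(t)|_k\big\|_{L^\infty},\qquad k\le20,
\]
are finite and continuous on $[0,T^*)$. For $t\le t_0$ they satisfy $E_k\le C\ep^2$ and $M_k\le C\ep$.

\subsection{A priori estimates}

Let $K\ge1$ and $t_0\leq T<T^*$. We assume that
\begin{equation}\label{boot}
M_1(t)\le K\ep,\qquad M_{10}(t)\le K\ep(1+t)^\delta\qquad(0\le t\le T),
\end{equation}
and work in $t\le T$. Constants $C$, and those in $O(\cdot)$, depend only on $W$ and $\mu$. Constants $C_K$, and those in $O_K(\cdot)$, may also depend on $K$. None depends on $T$ or $\ep$. We take $\ep$ small in terms of $K$, so that $C_K\ep^2\le\ep$ whenever this is needed.

\begin{pro}\label{apriori}
There is $C_*$, independent of $K$, such that \eqref{boot} and $\ep\le\ep_K$ imply the following on $[0,T]$.
\begin{enumerate}
\item[(a)] $M_0\le C_*\ep$ and $M_{10}\le C_*\ep(1+t)^\delta$.
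\item[(b)] If \eqref{sign0} holds with $C_0$ large in terms of $K$, then $M_1\le C_*\ep$.
\end{enumerate}
\end{pro}

We prepare the proof with five lemmas. None of them uses the sign condition. Define $N_a$ by
\begin{equation}\label{comm}
L\Gamma^av=L\Gamma^aw=h^{\alpha\beta}(\pa w)\pa_\alpha\pa_\beta\Gamma^aw+N_a .
\end{equation}
Then $N_a=0$ for $|a|=0$. For $1\le|a|\le k\le20$,
\begin{equation}\label{Na}
|N_a|\le C|\pa w|_k|\pa^2w|+C\sum_{\substack{i+j\le k\\ i\le k-1,\ j\le k-2}}|\pa w|_i|\pa^2w|_j .
\end{equation}
Indeed, $|\pa w|_{10}\le1$ by \eqref{boot}. So the Leibniz and chain rules bound each term of $N_a$ by $C|\pa w|_i|\pa^2w|_j$ with $i+j\le k$ and $j\le k-1$. If one of the fields $S,\Omega_j$ falls on the coefficient or is lost in a commutator, then $j\le k-2$. Thus $j=k-1$ only when exactly one translation falls on the coefficient. Those terms, and the terms with $i=k$, are covered by the first product in \eqref{Na}.

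\begin{lemma}\label{energy}
Under \eqref{boot},
\[
E_{20}\le C_K\ep^2(1+t)^{21\delta},\qquad \|L\Gamma^av\|_{L^2}\le C_K\ep^2(1+t)^{22\delta-1}\quad(|a|\le18).
\]
\end{lemma}

\begin{proof}
For $i+j\le20$ and $j\le19$ we claim that
\begin{equation}\label{prod}
\big\||\pa w|_i|\pa^2w|_j\big\|_{L^2}\le\frac{C\ep^2}{1+t}+\frac{C_K\ep(1+t)^\delta}{1+t}\,E_{\max\{i,j+1\}},
\end{equation}
and that the factor $(1+t)^\delta$ can be omitted if $j=0$. Substitute $w=w^0+v$. The product of the two free factors is at most $C\ep^2s^{-2}d^{-1}$, whose $L^2$ norm is $O(\ep^2/(1+t))$. In a mixed product, put the free factor in $L^\infty$ by \eqref{free1}. In $|\pa v|_i|\pa^2v|_j$ we have $\min\{i,j+1\}\le10$, so one factor is bounded by \eqref{boot} and \eqref{free1}. If $j=0$, we use the bound for $M_1$ here. This proves the claim.

For $\phi=\Gamma^av$, equation \eqref{comm} reads
\[
L\phi-h^{\alpha\beta}\pa_\alpha\pa_\beta\phi=h^{\alpha\beta}\pa_\alpha\pa_\beta\Gamma^aw^0+N_a=:g .
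\]
The energy
\[
\mathcal E=\int\Big(|\pa_t\phi|^2+c^2|\nabla\phi|^2+(1-c^2)(\dv\phi)^2+\sum_{j,l=1}^3h^{jl}\pa_j\phi\cdot\pa_l\phi\Big)dy
\]
is comparable to $\|\pa\phi\|_{L^2}^2$. By the symmetry of the matrices,
\[
\mathcal E'\le C\|\pa^2w\|_{L^\infty}\mathcal E+C\|g\|_{L^2}\mathcal E^{1/2}.
\]
The first term of $g$ has norm at most $C\ep(\ep+E_0)/(1+t)$, by the same splitting as above. Using \eqref{Na} and \eqref{prod} for the second, and setting $E_{-1}=0$, we get
\[
E_k(t)\le C\ep^2+C_K\ep\int_0^t\frac{\ep+E_k+(1+\tau)^\delta E_{k-1}}{1+\tau}\,d\tau .
\]
If $C_K\ep\le\delta/2$, Gronwall's inequality and induction give $E_k\le C_K\ep^2(1+t)^{(k+1)\delta}$ for $k\le20$. The second assertion follows from \eqref{comm}--\eqref{prod}.
\end{proof}

The next lemma is a form of the estimates in \cite{KS,Sideris00}. Put
\[
Q[\phi]=|\pa\phi|_2+t|L\phi| .
\]

\begin{lemma}\label{KSlemma}
Let $\phi$ be smooth and $t\ge t_0$. Then
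\begin{align}
d\,|\pa^2\phi|&\le CQ[\phi]&&\text{if } ct/16\le r\le9t,\label{KS1}\\
\pa_\alpha\pa_\beta\phi&=X_\alpha X_\beta\,\Pi_i\pa_r^2\phi+O(Q[\phi]/t)&&\text{if }|r-c_it|\le\theta t,\label{KS2}\\
t\|\pa^2\phi\|_{L^2(r\le R/2)}&\le C\|Q[\phi]\|_{L^2(r\le R)}&&\text{if } ct/4\le R\le ct/2 .\label{KS3}
\end{align}
\end{lemma}

\begin{proof}
We have $\pa_t=-(r/t)\pa_r+S/t$ and $\nabla=\omega\pa_r-r^{-1}\omega\times\Omega^0$. Let $Y=(-r/t,\omega)$. For $r\simeq t$, two applications of these identities to $\pa\phi$ give
\[
\pa_\alpha\pa_\beta\phi=Y_\alpha Y_\beta\,\pa_r^2\phi+O(|\pa\phi|_2/t).
\]
Consequently
\[
L\phi=\sum_{i=1,2}\Big(\frac{r^2}{t^2}-c_i^2\Big)\Pi_i\pa_r^2\phi+O(|\pa\phi|_2/t),
\]
and $(1+|r-c_it|)\,|\Pi_i\pa_r^2\phi|\le CQ[\phi]$ for $i=1,2$. This gives \eqref{KS1}. It also gives \eqref{KS2}, since $|Y-X|=|r-c_it|/t$ and the other cone is at distance comparable to $t$.

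For $r\le ct/2$, the identity for $\pa_t$ alone yields
\[
|\pa_t\nabla\phi|\le|\nabla^2\phi|+C|\pa\phi|_2/t,\qquad |\pa_t^2\phi|\le\tfrac14c^2|\nabla^2\phi|+C|\pa\phi|_2/t .
\]
Hence $|\cA\phi|\le\frac14c^2|\nabla^2\phi|+CQ[\phi]/t$. By Plancherel's theorem, $c^2\|\nabla^2\psi\|_{L^2}\le\|\cA\psi\|_{L^2}$ for compactly supported $\psi$. Take $\psi=\chi(\phi-\bar\phi)$, where $\bar\phi$ is the mean over $\{r\le R\}$ and $\chi$ is a standard cutoff in this ball, equal to one for $r\le R/2$. Poincar\'e's inequality gives
\[
c^2\|\chi\nabla^2\phi\|_{L^2}\le\tfrac14c^2\|\chi\nabla^2\phi\|_{L^2}+Ct^{-1}\|Q[\phi]\|_{L^2(r\le R)},
\]
and \eqref{KS3} follows.
\end{proof}

\begin{lemma}\label{point}
Under \eqref{boot}, for $t\ge t_0$,
\begin{align}
|\pa v|_{10}&\le C_K\ep^2t^{\eta-1}d^{-1/2}&&\text{if } r\le8t,\label{pt1}\\
Q[\Gamma^av]&\le C_K\ep^2t^{\eta-1}d^{-1/2}&&\text{if } ct/8\le r\le8t,\ |a|\le12 .\label{pt2}
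\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{energy},
\begin{equation}\label{QL2}
\|Q[\Gamma^av]\|_{L^2}\le C_K\ep^2t^{22\delta}\qquad(|a|\le18).
\end{equation}
Let $ct/8\le r\le8t$. The shell $\{y':\,||y'|-r|\le cd/200\}$ lies in the region of \eqref{KS1}, and $d$ is comparable to a constant on it. Apply Sobolev's inequality with one radial and two angular derivatives. This gives
\[
r\,d^{1/2}|\pa v|_{14}\le C\big\||\pa v|_{18}+d\,|\pa^2v|_{18}\big\|_{L^2(\mathrm{shell})}\le C_K\ep^2t^{22\delta}.
\]
With \eqref{free1} we deduce, for $|a|\le12$,
\[
t|L\Gamma^av|\le Ct\,|\pa w|_{12}|\pa^2w|_{12}\le C\ep^2t^{44\delta-1}d^{-1/2}.
\]
This proves \eqref{pt2}, and \eqref{pt1} for $r\ge ct/8$.

In the interior, \eqref{KS3} and \eqref{QL2} give
\begin{equation}\label{int}
\big\||\pa^2v|_{18}\big\|_{L^2(r\le ct/4)}\le C_K\ep^2t^{22\delta-1}.
\end{equation}
For $r\le ct/4$ we have $d\simeq t$. So for $|a|\le10$, by \eqref{free1} and \eqref{boot},
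\begin{align*}
|\pa L\Gamma^av|&\le C|\pa w|_{10}|\pa^3w|_{10}+C|\pa^2w|_5|\pa^2w|_{10}\\
&\le C_K\ep t^{\delta-1}\big(|\pa^2v|_{11}+\ep t^{-3}\big).
\end{align*}
Together with \eqref{int}, this yields $\|Q[\pa\Gamma^av]\|_{L^2(r\le ct/4)}\le C_K\ep^2t^{23\delta-1}$. A second use of \eqref{KS3} bounds $|\pa^3v|_{10}$ in $L^2(r\le ct/8)$ by $C_K\ep^2t^{23\delta-2}$. On that ball, the scaled Sobolev inequality now gives
\[
|\pa v|_{10}\le C\sum_{j=0}^2t^{j-3/2}\big\||\pa^{1+j}v|_{10}\big\|_{L^2(r\le ct/8)}\le C_K\ep^2t^{23\delta-3/2}.\qedhere
\]
\end{proof}

Near the cone $r=c_it$ we split $\pa\phi$ into an outgoing part and a remainder. Define
\[
V^i[\phi]=\frac r2\,\Pi_i\big(\pa_r\phi-c_i^{-1}\pa_t\phi\big),\qquad G^i[\phi]=\pa\phi-\frac1r\,V^i[\phi]\otimes X,\qquad P^i[\phi]=-\frac1{c_i}V^i[\pa_t\phi].
\]

\begin{lemma}\label{ident}
For smooth $\phi$, $t\ge t_0$ and $|r-c_it|\le\theta t$,
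\begin{gather}
r\,\pa_\alpha\pa_\beta\phi=X_\alpha X_\beta P^i[\phi]+O(Q[\phi]),\qquad \pa_rV^i[\phi]=P^i[\phi]+O(Q[\phi]),\label{id1}\\
\pa_rG^i[\phi]=O(Q[\phi]/t),\label{id2}\\
(\pa_t+c_i\pa_r)V^i[\phi]=-\frac r{2c_i}\Pi_iL\phi+O\Big(\sum_{|a|\le2}|G^i[\Gamma^a\phi]|\Big).\label{id3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{KS2}, both $P^i[\phi]$ and $\pa_rV^i[\phi]$ equal $r\Pi_i\pa_r^2\phi+O(Q[\phi])$. This gives \eqref{id1} and \eqref{id2}.

Since $\Delta=\pa_r^2+2r^{-1}\pa_r+r^{-2}\sum_j(\Omega_j^0)^2$, a direct computation gives
\[
(\pa_t+c_i\pa_r)V^i[\phi]=-\frac r{2c_i}\Pi_i(\pa_t^2-c_i^2\Delta)\phi-\frac12\Pi_i(\pa_t+c_i\pa_r)\phi-\frac{c_i}{2r}\Pi_i\sum_j(\Omega_j^0)^2\phi .
\]
The covector $X$ annihilates $\pa_t+c_i\pa_r$ and $\Omega_j^0$. So $(\pa_t+c_i\pa_r)\phi$ and $r^{-1}\Omega_j^0\phi$ are $O(|G^i[\phi]|)$. Since $(\Omega_j^0)^2\phi=\Omega_j^0(\Omega_j\phi+e_j\times\phi)$, the last two terms are admissible errors.

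It remains to compare $\pa_t^2-c_i^2\Delta$ with $L$. For $i=1$ we must bound
\[
r\,\omega\cdot\curl\curl\phi=\sum_j\Omega_j^0(\curl\phi)_j=\sum_j(\curl\Omega_j\phi)_j .
\]
This is admissible: for any $\psi$ the matrix $V^1[\psi]\otimes\omega$ is symmetric, so $|\curl\psi|\le C|G^1[\psi]|$. For $i=2$ we must bound
\[
r|\Pi_2\nabla\dv\phi|=|\Omega^0\dv\phi|\le\sum_j|\dv\Omega_j\phi| .
\]
This is admissible because $V^2[\psi]\otimes\omega$ is trace free, so $|\dv\psi|\le C|G^2[\psi]|$.
\end{proof}

We now define the characteristic fields and the Riccati variable:
\begin{gather*}
D_1=\pa_t+\Big(1+\frac\kappa{2r}\,\omega\cdot V^1[w]\Big)\pa_r,\qquad D_2=\pa_t+c\,\pa_r,\\
z=\cR_0(r-t,\omega)+\omega\cdot P^1[v].
\end{gather*}
In $z$ the free wave is replaced by its limit. This makes all errors in the equation for $z$ quadratic in $\ep$.

\begin{lemma}\label{transport}
Under \eqref{boot}, the following hold in $\cZ_i$ for $|a|\le10$:
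\begin{equation}\label{tr1}
|G^i[\Gamma^aw]|\le C\ep t^{-\mu},\qquad |D_iV^i[\Gamma^aw]|\le Ct|N_a|+C\ep t^{-1-2\sigma}.
\end{equation}
Moreover,
\begin{align}
&|D_2P^2[w]|\le C\ep t^{-1-2\sigma}&&\text{in }\cZ_2,\label{tr2}\\
&|P^1[w]-z\omega|\le C\ep t^{-3\sigma},\qquad \Big|D_1z+\frac\kappa{2t}z^2\Big|\le C_K\ep^2t^{-1-2\sigma}&&\text{in }\cZ_1 .\label{tr3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: The remainders.} Let $|a|\le12$. Integrate \eqref{id2} in $r$ from $(c_i-\theta)t$ to a point of $\cZ_i$. At the starting point $d\simeq t$ and $r\le t-1$. By \eqref{free1} and \eqref{pt2},
\begin{align*}
|G^i[\Gamma^aw^0]|&\le C\ep t^{-\mu}+C\ep t^{-2}\int\big(d^{1-\mu}+\mathbf 1_{r\ge t-1}\big)\,dr\le C\ep t^{-\mu},\\
|G^i[\Gamma^av]|&\le C_K\ep^2t^{\eta-3/2}\le C_K\ep^2t^{-\mu}.
\end{align*}
This proves the first bound in \eqref{tr1}. With \eqref{id3} it also gives
\begin{equation}\label{lin}
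|(\pa_t+c_i\pa_r)V^i[\Gamma^aw^0]|\le C\ep t^{-\mu}\qquad(|a|\le10).
\end{equation}

\emph{Step 2: The transport equations.} Let $|a|\le10$. In $\cZ_i$ we have $Q[\Gamma^aw]\le C\ep t^{\eta-1}$ and $|\pa w|\le K\ep/t$. So \eqref{id1} and Step 1 give
\begin{gather*}
r\,\pa_\alpha\pa_\beta\Gamma^aw=X_\alpha X_\beta\,\pa_rV^i[\Gamma^aw]+O(\ep t^{\eta-1}),\qquad |\pa_rV^i[\Gamma^aw]|\le C\ep t^\eta,\\
X_\alpha X_\beta h^{\alpha\beta}(\pa w)=r^{-1}B_i(V^i[w])+O(\ep t^{-\mu}).
\end{gather*}
Since $\eta-\mu\le-1-2\sigma$, it follows that
\[
r\,\Pi_ih^{\alpha\beta}\pa_\alpha\pa_\beta\Gamma^aw=r^{-1}\Pi_iB_i(V^i[w])\,\pa_rV^i[\Gamma^aw]+O_K(\ep^2t^{-1-2\sigma}).
\]
By \eqref{structure}, the main term vanishes for $i=2$. For $i=1$ it equals $\kappa r^{-1}(\omega\cdot V^1[w])\pa_rV^1[\Gamma^aw]$. Apply \eqref{id3} to $\Gamma^av$ and use \eqref{comm}. The result is
\begin{equation}\label{trV}
D_iV^i[\Gamma^aw]=-\frac r{2c_i}\Pi_iN_a+(\pa_t+c_i\pa_r)V^i[\Gamma^aw^0]+O_K(\ep^2t^{-1-2\sigma}).
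\end{equation}
With \eqref{lin}, this completes the proof of \eqref{tr1}.

Now take $\Gamma^a=\pa_t$ and write $P^i=P^i[w]$. We have $|P^i|\le C_K\ep$ by \eqref{boot}. By \eqref{id1},
\[
N_a=Dh^{\alpha\beta}(\pa w)[\pa\pa_tw]\,\pa_\alpha\pa_\beta w=-c_ir^{-2}B_i(P^i)P^i+O_K(\ep^2t^{\eta-3}).
\]
So \eqref{trV} becomes
\begin{equation}\label{trP}
D_iP^i=-\frac1{2c_ir}\Pi_iB_i(P^i)P^i+(\pa_t+c_i\pa_r)P^i[w^0]+O_K(\ep^2t^{-1-2\sigma}).
\end{equation}
For $i=2$ the quadratic term vanishes by \eqref{structure}, and \eqref{tr2} follows.

\emph{Step 3: The Riccati equation.} Put $e=\omega\cdot P^1[w^0]-\cR_0(r-t,\omega)$, so that $P^1=(z+e)\omega$. By \eqref{id1} and \eqref{free2}, $e\to0$ along each line $r-t=\mathrm{const}$. Such a line stays in $\cZ_1$ in the future. Hence
\[
e(r\omega,t)=-\int_0^\infty\omega\cdot\big((\pa_t+\pa_r)P^1[w^0]\big)\big((r+\tau)\omega,t+\tau\big)\,d\tau .
\]
Use \eqref{lin} with $\Gamma^a=\pa_t$ and $\Gamma^a=\pa_t^2$. This bounds $e$, $\pa_te$ and $(\pa_t+\pa_r)e$, and gives
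\[
|e|+|\pa_re|\le C\ep t^{1-\mu}=C\ep t^{-3\sigma}.
\]
The $\omega$-component of the free term in \eqref{trP} is exactly $(\pa_t+\pa_r)e$. Therefore
\[
D_1z=-\frac\kappa{2r}(z+e)^2-\frac\kappa{2r}(\omega\cdot V^1[w])\,\pa_re+O_K(\ep^2t^{-1-2\sigma}).
\]
Since $|z|+|V^1[w]|\le C_K\ep$ and $|r^{-1}-t^{-1}|\le Ct^{\sigma-2}$, this gives \eqref{tr3}.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}

Outside $\cZ_1\cup\cZ_2$ we have $t\le t_0$ or $d\ge t^\sigma$. Since $\eta<\sigma/2$, the estimates \eqref{free1}, \eqref{far} and \eqref{pt1} give $(1+t)|\pa w|_{10}\le C\ep$ there. Inside $\cZ_i$, by \eqref{tr1} and \eqref{id1},
\begin{equation}\label{reduce}
t|\pa\Gamma^aw|\le C|V^i[\Gamma^aw]|+C\ep\quad(|a|\le10),\qquad t|\pa^2w|\le C|P^i[w]|+C\ep .
\end{equation}

Call a point of $\cZ_i$ an \emph{entrance point} if $t=t_0$ or $|q|\ge t^\sigma/2$, where $q=r-c_it$. The backward integral curve of $D_i$ from any point of $\cZ_i$ reaches an entrance point without leaving $\cZ_i$. At an entrance point $d\simeq\jb q\simeq t^\sigma$, and so $t^\eta d^{-3/2}\simeq\jb q^{-\mu}$. Hence \eqref{free1}, \eqref{pt2} and \eqref{KS1} give there
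\begin{equation}\label{entr}
|V^i[\Gamma^aw]|\le C\ep\quad(|a|\le10),\qquad |P^i[v]|\le C_K\ep^2\jb q^{-\mu}.
\end{equation}

\emph{Proof of (a).} Integrate \eqref{tr1} from an entrance point, and use \eqref{Na}, \eqref{reduce} and \eqref{entr}. Since $N_a=0$ for $|a|=0$, we get $M_0\le C\ep$. For $1\le k\le10$ we get
\[
M_k(t)\le C\ep+C\int_0^t\frac{K\ep M_k+M_{k-1}^2}{1+\tau}\,d\tau .
\]
Let $\delta_k=2^{k-10}\delta$, and take $\ep$ so small that $CK\ep\le\delta_0$. By Gronwall's inequality and induction, $M_k\le C\ep(1+t)^{\delta_k}$, with $C$ independent of $K$. This proves (a).

\emph{Proof of (b).} By \eqref{tr2} and \eqref{entr}, $|P^2[w]|\le C\ep$ in $\cZ_2$. In view of \eqref{reduce} and \eqref{tr3}, it remains to show that $|z|\le C\ep$ in $\cZ_1$. If $\kappa=0$, this follows by integrating \eqref{tr3}. Otherwise we may assume $\kappa>0$, because \eqref{sign0} and the differential inequality in \eqref{tr3} are unchanged when $\kappa$, $z$ and $\cR_0$ all change sign.

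Choose $b(t)=C_K\ep^2t^{-2\sigma}$ so that, along every integral curve of $D_1$ in $\cZ_1$,
\begin{equation}\label{ode}
z'=-\frac\kappa{2t}z^2+g,\qquad |g|\le-b'=\frac{2\sigma b}t .
\end{equation}
At an entrance point, by \eqref{entr} and $t^{-2\sigma}\simeq\jb q^{-2}$,
\begin{equation}\label{entr2}
|z-\cR_0(q,\omega)|+2b\le C_K\ep^2\jb q^{-\mu}.
\end{equation}
Let $C_0$ exceed this last constant. Then \eqref{sign0} gives $z>2b$ at the entrance time $t_*$. At any time when $z=2b$ we have, for small $\ep$,
\[
(z-2b)'\ge\frac{2b}t(\sigma-\kappa b)>0 .
\]
So $z$ cannot reach $2b$ from above. Also $z+b$ is nonincreasing, by \eqref{ode}. With \eqref{entr2} and $|\cR_0|\le C\ep\jb q^{-\mu}$, we conclude that
\begin{equation}\label{trap}
2b(t)<z(t)\le z(t_*)+b(t_*)\le C\ep\,t_*^{-\sigma}
\end{equation}
as long as the curve stays in $\cZ_1$. This proves (b). \qed

\subsection{Proof of Theorem \ref{lag}}

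\emph{Part (i).} Enlarge $C_*$ so that $M_{10}\le C_*\ep$ on $[0,t_0]$. Take $K=2C_*$, then choose $C_0$, and finally $\ep_0$. Proposition \ref{apriori} improves \eqref{boot} by a factor of two. By continuity, \eqref{boot} holds on $[0,T^*)$. The continuation criterion gives $T^*=\infty$, and \eqref{decay0} is the bound for $M_1$.

In the remaining parts we may again assume $\kappa>0$. We use the following fact. Since $M_0\le C\ep$, an integral curve of $D_1$ satisfies $|(r-t)'|\le C\ep/t$. If it starts in $\cZ_1$ with $|r-t|\le t^\sigma/2$, it therefore stays in $\cZ_1$ for all later times.

\emph{Part (ii).} Outside $\cZ_1\cup\cZ_2$ we have $|\pa^2w|\le C\ep t^{-1+\eta-\sigma/2}$ for $t\ge t_0$. In $\cZ_i$, \eqref{id1} gives
\[
r\nabla\dv w=(\omega\cdot P^i[w])\,\omega+O(\ep t^{\eta-1}),
\]
and $\omega\cdot P^2[w]=0$. By \eqref{tr3} and \eqref{trap}, it suffices to prove that $\log t\,\sup z\to2/\kappa$. The supremum is over the section of $\cZ_1$ at time $t$.

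For the upper bound, fix $0<\lambda<1$ and follow a characteristic backward from time $t$. If it meets an entrance point at a time $t_*\ge t^\lambda$, then $z(t)\le C\ep t^{-\lambda\sigma}$ by \eqref{trap}. Otherwise it lies in $\cZ_1$ on $[t^\lambda,t]$. Let $\bar z$ solve \eqref{ode} with $g=0$ and agree with $z$ at time $t^\lambda$. Then
\[
(z-\bar z)'=-\frac\kappa{2\tau}(z+\bar z)(z-\bar z)+g\qquad(t^\lambda\le\tau\le t).
\]
Both $z$ and $\bar z$ are positive, so $|z-\bar z|\le b(t^\lambda)$. Hence
\[
z(t)\le\frac2{\kappa(1-\lambda)\log t}+b(t^\lambda).
\]
Letting $t\to\infty$ and then $\lambda\to0$ gives $\limsup\,(\log t\,\sup z)\le2/\kappa$.

For the lower bound, take a characteristic starting from $r=t=t_0$, and put $Z=z-b$. By \eqref{trap} and \eqref{ode},
\[
0<Z<z<2Z,\qquad \Big(\frac1Z\Big)'\le\frac\kappa{2t}\Big(\frac zZ\Big)^2 .
\]
Thus $1/Z\le1/Z(t_0)+2\kappa\log t$. It follows that $b/Z\to0$, that is, $z/Z\to1$. The same inequality now gives $1/Z\le(\kappa/2+o(1))\log t$, which is the required lower bound.

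\emph{Part (iii).} Enlarge $K$ so that $M_1\le K\ep$ and $K\ge2C_*$. By Proposition \ref{apriori}(a) and continuity, \eqref{boot} holds for every $T$. So \eqref{ode} and \eqref{entr2}, which do not use \eqref{sign0}, are available.

Given $(q,\omega)$, start a characteristic at time $t_*=\max\{t_0,(2|q|)^{1/\sigma}\}$ from $y=(t_*+q)\omega$. This is an entrance point, and the curve stays in $\cZ_1$. Along it,
\[
(z+b)'\le-\frac{\kappa}{2t} z^2 .
\]
Suppose $(z+b)(t_*)<0$. Then $z\le(z+b)(t_*)$ at all later times, and integration gives $z\to-\infty$. This contradicts $|z|\le C_K\ep$. Hence $z(t_*)\ge-b(t_*)$, and \eqref{entr2} gives $\cR_0(q,\omega)\ge-C_K\ep^2\jb q^{-\mu}$. \qed

\section{Global well-posedness in Eulerian coordinates}\label{sec3}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

We keep the normalization $c_1=1$. The data satisfy $|\nabla^kw_0|\le C\ep\jb y^{-k}$ and $|\nabla^kw_1|\le C\ep\jb y^{-1-k}$. By \eqref{data} and the chain rule,
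\[
(\Delta\rho_0)\circ\xi_0=-\Delta\dv w_0+O(\ep^2\jb y^{-4}),\qquad (\nabla\dv u_0)\circ\xi_0=\nabla\dv w_1+O(\ep^2\jb y^{-4}).
\]
Since $|\xi_0-y|\le C\ep$, evaluating the right sides at $\xi_0(y)$ instead of $y$ produces an error of the same size. Integration over planes gives
\begin{equation}\label{RR}
|\cR-\cR_0|\le C\ep^2\jb q^{-2}.
\end{equation}
Thus \eqref{sign}, with a larger constant, implies \eqref{sign0}.

Let $w$ be the solution given by Theorem \ref{lag}. Since $|\nabla w|\le C\ep$, the map $\xi=y+w$ is a diffeomorphism of $\R^3$ at each time. So \eqref{change} defines the solution of \eqref{E} for $t\ge0$, and \eqref{decay0} gives \eqref{decay}. Furthermore,
\[
(\nabla\rho)\circ\xi=-\nabla\dv w+O(|\nabla w||\nabla^2w|)=-\nabla\dv w+O(t^{-2}).
\]
Theorem \ref{lag}(ii) therefore gives \eqref{law} as $t\to+\infty$, once the time scaling is undone.

The reversal $(\rho,u,F)(t)\mapsto(\rho,-u,F)(-t)$ preserves \eqref{E}. It replaces $\cR(q,\omega)$ by $\cR(-q,-\omega)$, and so preserves \eqref{sign}. This proves (i) and (ii) for negative times.

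Conversely, \eqref{decay} with constant $K$ implies \eqref{decay0} with constant $CK$, by \eqref{change} and \eqref{L}. Part (iii) then follows from Theorem \ref{lag}(iii) and \eqref{RR}. Theorem \ref{main} is proved.

For the corollary we use the identity
\[
\frac1{4\pi}\int_{x\cdot\omega=q}\jb x^{-2-\mu}\,dA=\frac1{2\mu}\jb q^{-\mu}.
\]
It gives case (a) with $C_1=2\mu C_0$. For case (b), put
\[
\vartheta(r)=\frac1r\int_0^r\jb\lambda^{-\mu}\,d\lambda,\qquad w_*=\Lambda\sgn(\kappa)\,\frac y{r^3}\int_0^r\lambda^2\vartheta(\lambda)\,d\lambda .
\]
Both are smooth functions of $y$. At infinity, $\vartheta$ is a multiple of $1/r$ plus a symbol of order $-\mu$, so $(w_*,0)\in\cX$. We have $\dv w_*=\Lambda\sgn(\kappa)\vartheta$ and $-\Delta\vartheta=\mu\jb y^{-2-\mu}$. By Lemma \ref{free}, the pair $(w_0+\ep w_*,w_1)$ satisfies
\[
\sgn(\kappa)\cR_0\ge(\Lambda/2-C)\,\ep\jb q^{-\mu}.
\]
Fix $\Lambda=2C+2$. The norm of this pair is $O(\ep)$, so by \eqref{RR} it satisfies \eqref{sign} for small $\ep$. \qed

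\subsection{Proof of Theorem \ref{euler}}\label{sec32}

Rescale time so that the sound speed at $\rho=1$ is one. Then $\kappa$ becomes $-(\gamma+1)$. An irrotational flow is described by a scalar $w$ with
\[
u=-\nabla w,\qquad \pa_tw=\frac12|\nabla w|^2+\frac{\rho^{\gamma-1}-1}{\gamma-1}.
\]
We write $y$ for the Eulerian variable. The continuity equation becomes
\[
(\pa_t^2-\Delta)w=2\nabla w\cdot\nabla\pa_tw-(\nabla w\otimes\nabla w):\nabla^2w+(\gamma-1)\Big(\pa_tw-\frac12|\nabla w|^2\Big)\Delta w .
\]
This is a scalar equation of the form \eqref{L}, with $\cA=\Delta$ and $B_1(\zeta)=-(\gamma+1)\zeta=\kappa\zeta$. If the potential $w_0$ is normalized to vanish at infinity, then
\[
\|w_0\|_{(\mu-1)}+\big\|w_1-m\jb y^{-1}\big\|_{(\mu)}\le C\ep .
\]

In Section \ref{sec2}, set $\Omega_j=\Omega_j^0$, $\Pi_1=1$ and $\Pi_2=0$, and replace the polarization vector $\omega$ by $1$. Take $c=1/2$ in the definitions of $d$, $\theta$ and the regions. Then \eqref{structure} holds, and only the following points change.

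In Lemma \ref{free} the tail is carried by $\frac m2\pa_t\Phi$, with $\Phi$ as in \eqref{Phi}. This wave has data $(0,m/r)$ for $r\ge1$ and is constant for $r\le t-1$. No Helmholtz projection is needed, and \eqref{free1} follows as before. Kirchhoff's formula for $\pa_t^2w^0$ replaces \eqref{free2} by
\[
\lim_{t\to\infty}r\,\pa_t^2w^0=\cR_0(q,\omega):=\frac1{4\pi}\int_{y\cdot\omega=q}\big(\Delta w_1-\omega\cdot\nabla\Delta w_0\big)\,dA .
\]
By \eqref{id1}, this is again the limit of $P^1[w^0]$.

In Lemma \ref{energy}, the terms $c^2|\nabla\phi|^2+(1-c^2)(\dv\phi)^2$ are replaced by $|\nabla\phi|^2$. Lemma \ref{KSlemma} holds with the same proof. In Lemma \ref{ident}, identity \eqref{id3} is trivial for $i=2$, and for $i=1$ the last paragraph of the proof is not needed.

The remaining arguments use only these lemmas and \eqref{structure}. They give Theorem \ref{lag}, with $\nabla\pa_tw$ in place of $\nabla\dv w$ in (ii). Finally,
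\[
\Delta w_0=-\dv u_0,\qquad \Delta w_1=\Delta\rho_0+O(\ep^2\jb y^{-4}),\qquad \nabla\rho=\nabla\pa_tw+O(|\pa w||\pa^2w|).
\]
So \eqref{RR} holds, and we conclude as in the previous subsection. \qed

\end{document}
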